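\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Lag}{\mathrm{Lag}}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{\bf Non-holomorphic area minimizers\\ on K3~surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{\emph{2020 Mathematics Subject Classification}: 53C42, 14J28, 53D12.\\
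\emph{Keywords}: minimal surfaces, hyperk\"ahler rotation, K3 surfaces.}}

\begin{abstract}
We study whether the area-minimizing surfaces in a Ricci-flat K3 surface are holomorphic up to hyperk\"ahler rotation, and give a lattice-theoretic criterion for this to fail. Failure was known for certain metrics close to a degeneration. We prove that it occurs for every Ricci-flat metric: there are always infinitely many non-holomorphic surfaces which minimize area in their homology classes, and infinitely many non-holomorphic stable branched minimal spheres. The same construction shows that every polarized K3 surface contains infinitely many Lagrangian area minimizers with conical singularities.
\end{abstract}

%--------------------
\section{Introduction}
\label{sect:intro}

By Wirtinger's inequality, a complex curve in a K\"ahler manifold has the least area in its homology class. It is a classical problem to decide when, conversely, an area-minimizing or stable minimal surface has to be holomorphic.

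Up to orientation, this is so in complex projective space by Lawson--Simons \cite{LS73}, and for spheres in manifolds of positive bisectional curvature by Siu--Yau \cite{SY80}. Micallef \cite{Mic84} proved that a closed oriented stable minimal surface in a flat $4$-torus is holomorphic for some complex structure compatible with the metric. The remaining compact hyperk\"ahler $4$-manifolds are the K3 surfaces with Yau's Ricci-flat metrics \cite{Yau78}. Such a metric is K\"ahler for a $2$-sphere of complex structures. Every class of square at least $-2$ contains a curve which is holomorphic for one of them, and these classes generate the homology. Hence there is no homological obstruction to a positive answer to the following question, studied by Micallef and Wolfson \cite{MW06}:

\begin{quote}
\it Given a Ricci-flat metric on a K3 surface, is each component of an area minimizer holomorphic for one of the compatible complex structures?
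\end{quote}

Micallef and Wolfson found a metric, close to a flat Kummer orbifold, for which the answer is no. Foscolo \cite[Theorem~7.1]{Fos19} constructed collapsed metrics which contain a strictly stable non-holomorphic minimal sphere; see also \cite{FT24} for unstable examples. These results depend on an approximate description of the metric. As far as we know, the question has remained open for the metrics away from such degenerations.

In this paper, we answer it for all metrics. By a surface we mean a closed, connected and oriented one, possibly with branch points and self-intersections.

\begin{thm}[$\subseteq$ Theorem~\ref{thm:main}]
\label{thm:mainIntro}
For every Ricci-flat metric on a K3 surface, there exist
\begin{enumerate}[label=\textup{(\arabic*)}]
\item infinitely many surfaces of least area in their homology classes, and
\item infinitely many minimal spheres of least area in their homotopy classes, in particular stable,
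\end{enumerate}
none of which is holomorphic for any of the compatible complex structures.
\end{thm}

Thus the holomorphicity of area minimizers characterizes the flat metrics.

\begin{cor}[= Corollary~\ref{cor:flat}]
A compact hyperk\"ahler $4$-manifold is flat if and only if every surface of least area in its homology class is holomorphic for some parallel orthogonal complex structure.
\end{cor}

We also study the distribution of the classes in which holomorphicity fails. Call a cycle \emph{piecewise holomorphic} if each of its components is holomorphic for some compatible complex structure, which may depend on the component. In a class of non-negative square all homological minimizers are holomorphic. This threshold is sharp in every direction.

\begin{thm}[$\subseteq$ Theorem~\ref{thm:cone}]
For every Ricci-flat metric on a K3 surface, a positive proportion of the integral classes have no piecewise holomorphic area minimizer. The same holds inside any open cone which contains a nonzero real class of square zero.
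\end{thm}

A parallel problem concerns Lagrangian surfaces. Schoen and Wolfson \cite{SW01} minimized area among them in order to construct special Lagrangians. Their minimizers are special Lagrangian unless they have conical singularities, and Wolfson \cite{Wol05} gave an example of a K3 surface on which such singularities occur. On the other hand, Lai, Lin and Schaffler \cite{LLS21} proved that on a polarized K3 surface the special Lagrangians generate all Lagrangian classes, so that homology alone cannot force a singularity. We show that singularities appear nevertheless.

\begin{thm}[$\subseteq$ Theorem~\ref{thm:lag}]
Every polarized K3 surface, with its Ricci-flat metric, contains infinitely many Lagrangian spheres which have a conical singularity and minimize area among the Lagrangian spheres in their classes.
\end{thm}

Our starting point is the method of \cite{LLS21}, where hyperk\"ahler rotation and Riemann--Roch reduce the existence of calibrated spheres and torus fibrations to lattice theory and density arguments. These tools also appear in \cite{GW00,MW06}. We use them to find an elliptic fibration for one complex structure and a rational curve $C$ for another, such that a fiber plus $C$ has the least area among the piecewise holomorphic cycles in its class. Although the fibers have very negative intersection number with $C$, one of them must meet $C$ positively at some point. There a neck of Lawlor \cite{Law89} reduces the area. No approximation of the metric is involved.

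Section~\ref{sect:min} recalls the existence theory and carries out the geometric part of this argument. Section~\ref{sect:criterion} contains the lattice-theoretic part and the proofs of the theorems, with the Lagrangian case at the end.

%--------------------
\section{Area minimizers on K3 surfaces}
\label{sect:min}

We first fix the notation and state the known results that we use. We then give a sufficient condition for the union of two curves, holomorphic for different complex structures, to admit a competitor of smaller area.

\subsection{Three minimization problems}

Let $X$ be a K3 surface with a Ricci-flat metric. Such a metric is always hyperk\"ahler \cite{Hit74}. We identify $\pi_2(X)=H_2(X,\bZ)$ with the lattice
\[
\Lambda:=H^2(X,\bZ)\cong U^{\oplus3}\oplus E_8^{\oplus2}
\]
of signature $(3,19)$, and call an element of square $-2$ a \emph{root}. By Eichler's criterion \cite[Proposition~3.3]{GHS09}, every primitive vector can be moved into the first copy of $U$ by an isometry of $\Lambda$.

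Rescale the metric so that its K\"ahler classes have square $1$. They form the unit sphere of a positive definite $3$-dimensional subspace $P\subseteq\Lambda_\bR$. For a unit vector $u\in P$, let $X_u$ be the corresponding complex surface and $\omega_u$ its K\"ahler form. Then
\[
H^{1,1}(X_u,\bR)=\bR u\oplus P^\perp.
\]
An oriented tangent plane is a complex line for exactly one $u$, and it is then Lagrangian for $\omega_v$ if and only if $v\cdot u=0$. In particular, the special Lagrangians for $\omega_v$ are the complex curves on the surfaces $X_u$ with $u\perp v$. We call a unit vector $v\in P$ a \emph{polarization} if it is proportional to an integral class.

Write $x=x^++x^-$ according to $\Lambda_\bR=P\oplus P^\perp$, and put
\[
|x^\pm|:=\sqrt{\pm(x^\pm)^2},\qquad \|x\|^2:=|x^+|^2+|x^-|^2.
\]
There is a constant $K$ such that every Lipschitz $2$-cycle $S$ satisfies
\begin{equation}
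\label{eqn:wirtinger}
|[S]^+|\leq\area(S),\qquad \|[S]\|\leq K\area(S).
\end{equation}
The first inequality is Wirtinger's, and the second follows by integrating a basis of harmonic forms. Areas are counted with multiplicity.

A \emph{surface} in $X$ is a nonconstant weakly conformal Lipschitz map from a closed connected Riemann surface. It is \emph{holomorphic} if it is a holomorphic map to some $X_u$. This is equivalent to equality in Wirtinger's inequality. For $\gamma\in\Lambda$, let $A(\gamma)$ be the infimum of the areas of the Lipschitz maps $S^2\to X$ in the class $\gamma$.

\begin{thm}
\label{thm:existence}
Let $\gamma\in\Lambda$ be nonzero.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{ex:homology}
\textup{(\cite{FF60,Cha88,DSS20})} There is an integral current of least mass in the class $\gamma$. Any such current is a finite sum of branched minimal surfaces, whose areas add up to its mass. Each of them has the least area in its own homology class.
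\item\label{ex:homotopy}
\textup{(\cite{SU81,SY80})} There are finitely many branched minimal spheres, each of least area in its homotopy class, whose classes add up to $\gamma$ and whose areas add up to $A(\gamma)$.
\item\label{ex:lag}
\textup{(\cite{SW01}, see also \cite{Wol05})} Let $v$ be a polarization and let $f\colon S^2\to X$ be a Lipschitz map in the class $\gamma$ with $f^*\omega_v=0$. There are finitely many weakly conformal Lipschitz Lagrangian spheres, each of least area among the Lagrangian spheres in its class, whose classes add up to $\gamma$ and whose areas add up to at most $\area(f)$. Each is a smooth immersion away from finitely many branch points and finitely many \emph{conical singularities}, that is, points with a non-flat tangent cone. If it has no conical singularity, then it is special Lagrangian.
\end{enumerate}
\end{thm}

Part~\ref{ex:homotopy} is usually stated for the energy, which has the same infimum as the area because the domain is a sphere.

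\subsection{Curves obtained by hyperk\"ahler rotation}

The next lemma is standard; compare \cite[Sections~2 and~3]{LLS21}. Recall that an irreducible curve on a K3 surface has square at least $-2$, with equality exactly for the smooth rational curves, called $(-2)$-curves \cite[Chapter~VIII]{BHPV04}.

\begin{lemma}
\label{lemma:rotation}
Let $\gamma\in\Lambda$ be nonzero with $\gamma^2\geq-2$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{rot:effective}
We have $\gamma^+\neq0$, and $\gamma$ is effective on $X_u$ for $u=\gamma^+/|\gamma^+|$.
\item\label{rot:fibration}
Suppose that $\gamma$ is primitive and isotropic, and that $\gamma\cdot C>0$ for every $(-2)$-curve $C$ on $X_u$. Then $\gamma$ is the fiber class of an elliptic fibration $X_u\to\bP^1$ with at most $24$ critical points, each of which is a node or an ordinary cusp of its fiber.
\end{enumerate}
\end{lemma}

\begin{proof}
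Choose $u$ with $\gamma^+\in\bR_{\geq0}u$. Then $\gamma$ has type $(1,1)$ on $X_u$, so $\gamma$ or $-\gamma$ is effective by Riemann--Roch. A nonzero effective class pairs positively with $u$, which proves \ref{rot:effective}.

In \ref{rot:fibration}, the hypothesis and the Hodge index theorem show that every irreducible curve $C$ on $X_u$ satisfies $\gamma\cdot C\geq0$, with equality only if $[C]$ is a multiple of $\gamma$. As $\gamma$ is primitive and isotropic, all members of $|\gamma|$ are reduced and irreducible, and any two of them are disjoint. By Riemann--Roch $|\gamma|$ contains a pencil, which therefore defines a fibration by integral curves of arithmetic genus one. A singular fiber has one node or one cusp, and contributes $1$ or $2$ to the Euler number $24$.
\end{proof}

\subsection{Finding a positive intersection}

In this subsection and the next, $\pi\colon X_u\to\bP^1$ is a fibration as in Lemma~\ref{lemma:rotation}~\ref{rot:fibration} with fiber class $\ell$, and $C$ is a $(-2)$-curve on $X_{u'}$, where $u'\neq\pm u$.

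\begin{lemma}
\label{lemma:positive}
If $\ell\cdot C\leq-26$, then at some point $C$ meets a smooth fiber of $\pi$ transversally and with sign $+1$.
\end{lemma}

\begin{proof}
Let $f:=\pi|_C$, a smooth map of degree $\ell\cdot C$ between Riemann spheres. It suffices to show that its Jacobian $|\partial f|^2-|\bar\partial f|^2$ is positive somewhere. Indeed, the set where this holds has open image, so it meets a smooth fiber, and the sign of the Jacobian is the sign of the intersection.

Assume instead that $|\partial f|\leq|\bar\partial f|$ everywhere. Since $u'\neq\pm u$, the tangent planes of $C$ are totally real in $X_u$. The complex linear map $d\pi$ is thus determined by its restriction to $TC$. By compactness, there is $c>0$ such that
\[
|\bar\partial f|\geq c\,|d\pi|\quad\text{along }C.
\]
Now $\bar\partial f$ is a section of the line bundle $\overline{T^*C}\otimes f^*T\bP^1$, whose degree is
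\[
2+2\,\ell\cdot C\leq-50,
\]
and it vanishes only at critical points of $\pi$. At a node or a cusp, the partial derivatives of $\pi$ generate an ideal which contains the square of the maximal ideal. Hence $|\bar\partial f|\geq c'|z|^2$ for some $c'>0$, where $z$ is a coordinate on $C$ centered at a zero. On a small circle, $\bar\partial f$ therefore has the same winding number as its Taylor polynomial of order two. This is a trigonometric polynomial of degree at most $2$, so the winding number lies between $-2$ and $2$. As there are at most $24$ zeros, the degree is at least $-48$, a contradiction.
\end{proof}

\subsection{Reducing the area}

The local step in the next proposition is the two-dimensional case of the angle criterion of Morgan \cite{Mor82} and Lawlor \cite{Law89}. We write down Lawlor's neck because we need to know that the competitor is a Lagrangian annulus.

\begin{prop}
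\label{prop:surgery}
Suppose that $\ell\cdot C\leq-26$, and let $v\in P$ be a unit vector orthogonal to $u$ and $u'$. Then there is a piecewise smooth map $h\colon T^2\to X$ such that
\[
[h]=\ell+[C],\qquad h^*\omega_v=0,\qquad \area(h)<|\ell^+|+|[C]^+|.
\]
\end{prop}

\begin{proof}
Let $F$ be a smooth fiber which meets $C$ transversally and positively at $p$. Both are Lagrangian for $\omega_v$. In suitable unitary coordinates on $T_pX_v$, their tangent planes are
\[
\Pi_0=\bR^2,\qquad \Pi_1=e^{i\theta_1}\bR\times e^{i\theta_2}\bR,\qquad 0<\theta_1,\theta_2<\pi.
\]
With their product orientations these planes intersect negatively. So the oriented tangent planes are $-\Pi_0$ and $\Pi_1$, up to reversing both. The form $dz_1\wedge dz_2$ takes the values $-1$ and $e^{i(\theta_1+\theta_2)}$ on them. These values differ because $u\neq u'$, so $\theta_1+\theta_2\neq\pi$. Exchanging the two planes replaces $\theta_j$ by $\pi-\theta_j$. Hence we may assume that $\theta_1+\theta_2<\pi$, that is, $\tan(\theta_1/2)\tan(\theta_2/2)<1$.

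Choose $a,b,T>0$ with
\[
\frac ba\tanh T=\tan\frac{\theta_1}{2},\qquad
\frac ab\tanh T=\tan\frac{\theta_2}{2}.
\]
The functions $\zeta_1=a\cosh s+ib\sinh s$ and $\zeta_2=b\cosh s+ia\sinh s$ satisfy $\zeta_1'=i\bar\zeta_2$ and $\zeta_2'=i\bar\zeta_1$. Define an annulus by
\[
N(s,\tau)=\bigl(e^{i\theta_1/2}\zeta_1(s)\cos\tau,\;e^{i\theta_2/2}\zeta_2(s)\sin\tau\bigr),
\qquad |s|\leq T,\quad \tau\in\bR/2\pi\bZ.
\]
Its oriented boundary is that of two solid ellipses, in $-\Pi_0$ and in $\Pi_1$, each of area $\pi|\zeta_1\zeta_2|(T)$. The Hermitian product of $\partial_sN$ and $\partial_\tau N$ vanishes, so $N$ is Lagrangian. Both vectors have squared length $|\zeta_1|^2\sin^2\tau+|\zeta_2|^2\cos^2\tau$. Since $(\zeta_1\zeta_2)'=i(|\zeta_1|^2+|\zeta_2|^2)$ and $\mathrm{Re}(\zeta_1\zeta_2)=ab>0$, we get
\[
\area(N)=\pi\int_{-T}^T\bigl(|\zeta_1|^2+|\zeta_2|^2\bigr)\,ds
=2\pi\,\mathrm{Im}(\zeta_1\zeta_2)(T)
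<2\pi|\zeta_1\zeta_2|(T).
\]

Since $F$ and $C$ are transverse Lagrangians, there is a Darboux chart at $p$, with values in $T_pX$ and derivative the identity, which takes them to their tangent planes. Dilate the ellipses and the annulus by a small factor $\lambda$, and replace the former by the latter. The metric is Euclidean up to a factor $1+O(\lambda)$ on this region, so the area decreases. The result is a connected sum of the torus $F$ and the sphere $C$. Its class is $\ell+[C]$ because the change takes place in a ball.
\end{proof}

To obtain statements about spheres, we use the familiar fact that a large cover of a torus can be cut open along comparatively short curves. In the Lagrangian case we need Allcock's isoperimetric inequality \cite{All98} (see also \cite[Section~3.5]{Gro96}): a loop of length $L$ in $\bR^4$ which encloses zero symplectic area bounds a Lipschitz Lagrangian disc of area $O(L^2)$.

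\begin{lemma}
\label{lemma:spheres}
For every piecewise smooth map $h\colon T^2\to X$, there are Lipschitz maps $f_n\colon S^2\to X$ such that
\[
\area(f_n)\leq n^2\area(h)+O(n),\qquad \|[f_n]-n^2[h]\|=O(n).
\]
If $v$ is a polarization and $h^*\omega_v=0$, then we can take $f_n^*\omega_v=0$.
\end{lemma}

\begin{proof}
View $h$ as a $\bZ^2$-periodic map on $\bR^2$ and restrict it to $[0,n]^2$. Divide the boundary into $4n$ unit segments, and join the images of their endpoints to a base point by paths of bounded length. This gives $4n$ loops of bounded length. As $X$ is compact and simply connected, they bound discs of bounded area. The square and these discs form a sphere $f_n$ with the stated area. Integrating harmonic forms gives the estimate for its class.

In the Lagrangian case, let $Y\to X$ be the circle bundle whose Euler class is the primitive integral multiple of $v$, with a connection of curvature proportional to $\omega_v$. It is a compact contact manifold, and it is simply connected because $\Lambda$ is unimodular. Any two of its points are joined by a horizontal path of bounded length, which can be taken short if the points are close. Since $h^*\omega_v=0$, the map $\bR^2\to X$ lifts horizontally to $Y$. Performing the construction there gives $4n$ horizontal loops of bounded length.

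Each of these loops has a null-homotopy in $Y$ divided into a bounded number of small triangles. Replace the interior edges by short horizontal paths. The boundary of each triangle then projects to a short loop in a Darboux ball with trivial holonomy, which thus encloses zero symplectic area. Filling these loops by Allcock's inequality gives the required Lagrangian discs of bounded area in $X$.
\end{proof}

%--------------------
\section{A criterion for non-holomorphicity}
\label{sect:criterion}

In this section, we bound the area of piecewise holomorphic cycles from below by linear functions on the lattice. We then find a bound of this kind which is attained by a pair of curves as in Proposition~\ref{prop:surgery}. The theorems follow by minimizing area below this bound.

To treat all cases together, let $E$ be either $\Lambda$ or the Lagrangian lattice
\[
\Lag(X,v):=v^\perp\cap\Lambda
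\]
of a polarization $v$. Put $P_E:=P\cap E_\bR$ and $d:=\dim P_E$, so that $d=3$ or $d=2$ respectively. In both cases $E_\bR=P_E\oplus P^\perp$, and $E$ contains $U^{\oplus d}\oplus E_8^{\oplus2}$. If $u\in P_E$, then every curve on $X_u$ has its class in $E$.

\subsection{Supporting classes}

We call $\phi\in\Lambda_\bR$ a \emph{supporting class} for $E$ if
\begin{equation}
\label{eqn:supporting}
\phi\cdot\gamma\leq|\gamma^+|\quad\text{for all }\gamma\in E\text{ with }\gamma^2\geq-2.
\end{equation}
This imitates the duality between area and calibrations \cite{Fed74}, but it is tested on holomorphic curves only.

\begin{lemma}
\label{lemma:criterion}
Let $\phi$ be a supporting class for $E$ and let $S$ be a surface with $[S]\in E$. If $\area(S)<\phi\cdot[S]$, then $[S]^2\leq-4$ and $S$ is not holomorphic. Moreover, every unit vector $u\in P$ satisfies
\begin{equation}
\label{eqn:ratio}
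1-K\|\phi-u\|<\frac{u\cdot[S]}{\area(S)}<1.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqn:wirtinger} we have $|[S]^+|<\phi\cdot[S]$. Hence $[S]$ is not a positive multiple of an integral class of square at least $-2$. In particular $[S]^2\leq-4$, and $S$ does not cover an irreducible curve on any $X_u$. The upper bound in \eqref{eqn:ratio} follows. For the lower bound, use $u\cdot[S]\geq\phi\cdot[S]-\|\phi-u\|\,\|[S]\|$ and \eqref{eqn:wirtinger}.
\end{proof}

\subsection{The lattice-theoretic construction}

To a root $\delta$ we attach the real isotropic class
\[
\widehat\delta:=\frac{\delta^+}{|\delta^+|}+\frac{\delta^-}{|\delta^-|}.
\]
It satisfies $\widehat\delta\cdot\delta=|\delta^+|-|\delta^-|<0$. The following proposition is the main step of the paper.

\begin{prop}
\label{prop:lattice}
Let $\delta\in E$ be a root and $0<\eta<1/4$. Then there exist a primitive isotropic $\ell\in E$, a number $0<t<\eta$, a unit vector $u'\in P_E$, and a $(-2)$-curve $C$ on $X_{u'}$ such that the following hold for
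\[
u:=\frac{\ell^+}{|\ell^+|},\qquad \phi:=u-t\,\frac{\ell}{|\ell^+|}.
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{lat:close} $\bigl\|\ell/|\ell^+|-\widehat\delta\bigr\|<\eta$.
\item\label{lat:support} $\phi$ is a supporting class for $E$, with $\phi\cdot\ell=|\ell^+|$ and $\phi\cdot C=|[C]^+|$.
\item\label{lat:negative} $u'\neq\pm u$ and $\ell\cdot C\leq-26$.
\item\label{lat:nef} $\ell$ pairs positively with every $(-2)$-curve on $X_u$.
\end{enumerate}
\end{prop}

The difficulty is that \eqref{eqn:supporting} consists of infinitely many inequalities, which must be controlled while $\ell$ grows. We overcome it by choosing $\ell$ inside a fixed maximal isotropic subspace $W\subseteq E_\bR$. Such a subspace is the graph of a linear map $\sigma\colon P_E\to P^\perp$ with $|\sigma(y)|=|y|$. Write $w(y):=y+\sigma(y)$, and define a linear map $\rho\colon E_\bR\to P_E$ by
\[
w(y)\cdot\gamma=y\cdot\rho(\gamma)\quad\text{for all }y\in P_E.
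\]
Then every $\gamma\in E_\bR$ decomposes as
\begin{equation}
\label{eqn:decomp}
\gamma=\gamma^++\sigma\bigl(\gamma^+-\rho(\gamma)\bigr)+z,\qquad z\in P^\perp\cap W^\perp.
\end{equation}
If $W$ is rational, then $\rho(E)$ is discrete, since it pairs integrally with the projection of $W\cap E$ to $P_E$.

\begin{lemma}
\label{lemma:bound}
Let $u\in P_E$ be a unit vector, let $\gamma\in E_\bR$, and put $r:=-w(u)\cdot\gamma$. If $|\gamma^+|-u\cdot\gamma\leq r/4$, then
\[
|\rho(\gamma)|^2+2r|\gamma^+|\leq-2\gamma^2.
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho(\gamma)$ and $y=\gamma^+-|\gamma^+|u$. Then $u\cdot\rho=-r$ and
\[
|y|^2=2|\gamma^+|\bigl(|\gamma^+|-u\cdot\gamma\bigr)\leq\tfrac12r|\gamma^+|.
\]
By \eqref{eqn:decomp} and the inequality $2y\cdot\rho\leq2|y|^2+\frac12|\rho|^2$, we obtain
\[
\gamma^2\leq2\gamma^+\cdot\rho-|\rho|^2
=-2r|\gamma^+|+2y\cdot\rho-|\rho|^2
\leq-r|\gamma^+|-\tfrac12|\rho|^2.\qedhere
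\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
Put $R:=3^{17}$ and $u_1:=\delta^+/|\delta^+|$. We proceed in four steps.

\medskip\noindent\emph{Step 1: the choice of $W$.}
The rational maximal isotropic subspaces are dense among the real ones. Indeed, there is one in $U^{\oplus d}_\bR$, the group $O(E_\bR)$ acts transitively by Witt's theorem, and $O(E_\bQ)$ is dense in $O(E_\bR)$ because the latter is generated by reflections. Hence we can choose a rational $W$ such that
\[
\|w(u_1)-\widehat\delta\|<\eta,\qquad w(u_1)\cdot\delta<0,
\]
and
\begin{equation}
\label{eqn:genericW}
|z|^2>8R^2\quad\text{for all nonzero }z\in E\cap P^\perp\cap W^\perp.
\end{equation}
The first two conditions are open and hold whenever $\widehat\delta\in W$. The third asks $W$ not to be orthogonal to any of finitely many nonzero vectors of $P^\perp$, which is an open and dense condition.

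\medskip\noindent\emph{Step 2: reduction to finitely many roots.}
All unit vectors $u\in P_E$ near $u_1$ satisfy
\begin{equation}
\label{eqn:nearRoot}
\|w(u)-\widehat\delta\|<\eta,\qquad |\delta^+|-u\cdot\delta<-\eta\,w(u)\cdot\delta.
\end{equation}
Among them choose $u_0$ which is not orthogonal to any nonzero element of $\rho(E)$, and not proportional to $\gamma^+$ for any root $\gamma$. This excludes only a set of measure zero. As $\rho(E)$ is discrete, there are $r_0>0$ and an open spherical cap $\cO\subseteq P_E$ around $u_0$ such that
\begin{equation}
\label{eqn:gap}
|u\cdot\rho|\geq r_0\quad\text{for all }u\in\cO\text{ and }\rho\in\rho(E)\text{ with }0<|\rho|\leq2.
\end{equation}
Let $\cR$ be the set of roots $\gamma\in E$ with $|\gamma^+|\leq2/r_0$. It is finite because $|\gamma^-|^2=|\gamma^+|^2+2$. Shrink $\cO$ so that \eqref{eqn:nearRoot} holds on it, and so that none of its elements is proportional to $\gamma^+$ with $\gamma\in\cR$.

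\medskip\noindent\emph{Step 3: the supporting class and the curve.}
Fix any $u\in\cO$ and define
\[
t:=\inf\left\{\frac{|\gamma^+|-u\cdot\gamma}{-w(u)\cdot\gamma}\;:\;\gamma\in E,\ \gamma^2\geq-2,\ w(u)\cdot\gamma<0\right\}.
\]
Then $\phi:=u-t\,w(u)$ is a supporting class, and $t<\eta<1/4$ by \eqref{eqn:nearRoot}. Consider a class $\gamma$ for which the quotient is at most $1/4$. Lemma~\ref{lemma:bound} shows that $\gamma$ is a root with $0<|\rho(\gamma)|\leq2$. So $-w(u)\cdot\gamma\geq r_0$ by \eqref{eqn:gap}, and the same lemma gives $\gamma\in\cR$. It follows that the infimum is attained by some $\gamma\in\cR$, and that $t>0$ by the choice of $\cO$.

By Lemma~\ref{lemma:rotation}, this $\gamma$ is a sum of irreducible curves $C_i$ on $X_{u'}$, where $u'=\gamma^+/|\gamma^+|\neq\pm u$. We have $\phi\cdot C_i\leq|[C_i]^+|$ for each $i$, while
\[
\sum_i\phi\cdot C_i=\phi\cdot\gamma=|\gamma^+|=\sum_i|[C_i]^+|.
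\]
Thus equality holds for each $i$. Let $C$ be a component with $w(u)\cdot C<0$. It also attains the infimum, so it is a $(-2)$-curve with $w(u)\cdot C\leq-r_0$.

\medskip\noindent\emph{Step 4: the choice of $\ell$.}
Let $W_\bZ:=W\cap E$. Call a primitive $\ell\in W_\bZ$ \emph{bad} if some root $\gamma\in E\cap W^\perp$ satisfies $\gamma^+\in\bR\ell^+$. We claim that infinitely many primitive $\ell\in W_\bZ$ with $\ell^+/|\ell^+|\in\cO$ are not bad.

By \eqref{eqn:decomp}, a root in $E\cap W^\perp$ has the form $\gamma=w(\gamma^+)+z$ with $|z|^2=2$. The vector $z$ depends only on the image of $\gamma$ in $(E\cap W^\perp)/W_\bZ$. This is an even negative definite lattice of rank $19-d\leq17$, and its roots are distinct modulo $3$. So $z$ takes at most $R$ values. If $\ell$ is bad, then $z+c\ell\in E$ for one of these values and some $c\in\bR$. Fix $z$.
\begin{itemize}
\item Suppose that $z\notin E_\bQ$. Then these $\ell$ lie on one line. Indeed, for two independent ones the relation $c\ell-c'\ell'\in E$ would force $c\in\bQ$, and so $z\in E_\bQ$.
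\item Suppose that $z\in E_\bQ$, and let $n$ be the least positive integer with $nz\in E$. Then $n>2R$ by \eqref{eqn:genericW}. The number $k:=nc$ is an integer because $\ell$ is primitive, and it is prime to $n$ because $n$ is minimal. Since $k\ell\equiv-nz$ modulo $nE$, the vector $\ell$ is congruent to a multiple of $nz$. So it lies in one of at most $n$ among the $n^d$ cosets of $nW_\bZ$ in $W_\bZ$.
\end{itemize}
Count the points of $W_\bZ$ in the cone $\{\ell^+/|\ell^+|\in\cO\}$ in order of size. The bad ones have upper density at most $R/(2R)=1/2$. The primitive ones have density $1/\zeta(d)\geq6/\pi^2>1/2$. This proves the claim.

Choose such an $\ell$ with $|\ell^+|\geq26/r_0$, and apply Step~3 to $u=\ell^+/|\ell^+|$. Since $\ell=|\ell^+|\,w(u)$, we obtain \ref{lat:close}, \ref{lat:support} and \ref{lat:negative}. Finally, let $\gamma$ be the class of a $(-2)$-curve on $X_u$, so that $|\gamma^+|=u\cdot\gamma$. As $\phi$ is supporting and $t>0$, we have $\ell\cdot\gamma\geq0$. Suppose that $\ell\cdot\gamma=0$. Then $u\cdot\rho(\gamma)=0$, and $|\rho(\gamma)|\leq2$ by Lemma~\ref{lemma:bound}. By \eqref{eqn:gap} we get $\rho(\gamma)=0$, that is, $\gamma\in W^\perp$. This is impossible since $\ell$ is not bad, which proves \ref{lat:nef}.
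\end{proof}

\begin{cor}
\label{cor:competitor}
With the notation of Proposition~\ref{prop:lattice}, we have $\|\phi-\widehat\delta^{\,+}\|<3\eta$, and $\ell$ is the class of a smooth torus of area $\phi\cdot\ell$. Moreover, there exist a piecewise smooth map $h\colon T^2\to X$ and a Lipschitz map $f\colon S^2\to X$ such that
\[
\area(h)<\phi\cdot[h],\qquad\area(f)<\phi\cdot[f].
\]
If $E=\Lag(X,v)$, then both maps can be taken Lagrangian for $\omega_v$.
\end{cor}

\begin{proof}
The first assertion follows from \ref{lat:close} and $\|\phi-u\|=\sqrt2\,t$. By \ref{lat:nef} and Lemma~\ref{lemma:rotation}, $\ell$ is the fiber class of an elliptic fibration on $X_u$. By \ref{lat:negative}, we may apply Proposition~\ref{prop:surgery}, using the given $v$ in the Lagrangian case. It yields $h$ with
\[
\area(h)<|\ell^+|+|[C]^+|=\phi\cdot[h].
\]
Take $f=f_n$ from Lemma~\ref{lemma:spheres} with $n$ large.
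\end{proof}

\subsection{Existence of non-holomorphic minimizers}

Let $E=\Lambda$. We first check that the construction can be performed near every isotropic direction.

\begin{lemma}
\label{lemma:dense}
The classes $\widehat\delta$, for the roots $\delta\in\Lambda$, are dense in the set of $x\in\Lambda_\bR$ with $|x^+|=|x^-|=1$.
\end{lemma}

\begin{proof}
The rational isotropic rays are dense among the real ones, as in Step~1 above. So it suffices to approximate $e/|e^+|$ for a primitive isotropic $e\in\Lambda$. By Eichler's criterion, $e$ is orthogonal to a root $\delta$. Then $\delta_n:=\delta+ne$ is a root, and $\widehat\delta_n\to e/|e^+|$.
\end{proof}

\begin{thm}
\label{thm:main}
Let $X$ be a K3 surface with a Ricci-flat metric, and let $\omega_u$ be any of its K\"ahler forms. Then there is a sequence of non-holomorphic branched minimal surfaces $S_n$, each of least area in its homology class, such that no two of them cover the same surface, $[S_n]^2\leq-4$, and
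\begin{equation}
\label{eqn:limit}
\lim_{n\to\infty}\frac{1}{\area(S_n)}\int_{S_n}\omega_u=1.
\end{equation}
The same holds for branched minimal spheres of least area in their homotopy classes.
\end{thm}

\begin{proof}
Let $\epsilon>0$. By Lemma~\ref{lemma:dense} and Corollary~\ref{cor:competitor}, there are a supporting class $\phi$ with $K\|\phi-u\|<\epsilon$ and a sphere $f$ with $\area(f)<\phi\cdot[f]$. Apply part \ref{ex:homology} or part \ref{ex:homotopy} of Theorem~\ref{thm:existence} to $[f]$. In either case we obtain minimizing surfaces $\Sigma_i$ with
\[
\sum_i\area(\Sigma_i)\leq\area(f)<\sum_i\phi\cdot[\Sigma_i].
\]
One of them, say $S$, satisfies $\area(S)<\phi\cdot[S]$. By Lemma~\ref{lemma:criterion} it is not holomorphic, it has $[S]^2\leq-4$, and
\[
1-\epsilon<\frac{u\cdot[S]}{\area(S)}<1.
\]
Letting $\epsilon\to0$, we get a sequence along which this ratio is positive and strictly increases to $1$. The absolute value of the ratio is unchanged by passing to a branched cover, so no two members cover the same surface.
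\end{proof}

\begin{cor}
\label{cor:flat}
A compact hyperk\"ahler $4$-manifold is flat if and only if every surface of least area in its homology class is holomorphic for some parallel orthogonal complex structure.
\end{cor}

\begin{proof}
The manifold is a flat torus or a K3 surface. On a K3 surface the holonomy is $SU(2)$, so the only parallel orthogonal complex structures are those of the $X_u$, and Theorem~\ref{thm:main} applies.

The flat case is known \cite{Mic84}, and for homological minimizers it can be seen as follows. A nonzero class has non-negative square for one of the two orientations. After a hyperk\"ahler rotation it becomes a semipositive integral $(1,1)$-class, which contains an effective divisor. Thus every minimizer in the class attains equality in Wirtinger's inequality.
\end{proof}

\subsection{Distribution of the classes without holomorphic minimizers}

The area saved by the neck grows linearly with the class, so the saving persists in an open set of directions. In the physics literature, such a saving relative to piecewise calibrated cycles is called recombination \cite{DLMS20}.

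\begin{thm}
\label{thm:cone}
For every Ricci-flat metric on $X$, there is an open cone $\cU\subseteq\{x\in\Lambda_\bR:x^2<0\}$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{cone:closure} The closure of $\cU$ contains every real class of square zero.
\item\label{cone:saving} For every compact $B\subseteq\cU$ there is $c>0$ such that, for all but finitely many integral classes $\gamma\in\bR_{>0}B$, every piecewise holomorphic cycle $Z$ in the class $\gamma$ satisfies
\[
A(\gamma)\leq(1-c)\area(Z).
\]
\end{enumerate}
In particular, the classes with no piecewise holomorphic area minimizer have positive lower density in every open cone which contains a nonzero class of square zero.
\end{thm}

\begin{proof}
The function $A$ is even and subadditive on $\Lambda$, so $A(\gamma)=O(\|\gamma\|)$. Therefore $A_\infty(\gamma):=\lim_nA(n\gamma)/n$ extends to a seminorm on $\Lambda_\bR$, and
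\begin{equation}
\label{eqn:stable}
A(\gamma)=A_\infty(\gamma)+o(\|\gamma\|).
\end{equation}
To see \eqref{eqn:stable}, fix $\epsilon>0$. Every large $\gamma$ can be written as $n\beta+e$, with $\beta$ in a finite subset of $\Lambda$ depending only on $\epsilon$ and with $\|e\|\leq\epsilon\|\gamma\|$. Then apply subadditivity.

Define $\nu(x):=\sup_\phi\phi\cdot x$, where $\phi$ runs over the supporting classes for $\Lambda$. These form a bounded set because the roots span $\Lambda_\bR$, so $\nu$ is continuous. Applying \eqref{eqn:supporting} to the components of a piecewise holomorphic cycle $Z$ gives $\area(Z)\geq\nu([Z])$. Put
\[
\cU:=\{x\in\Lambda_\bR:A_\infty(x)<\nu(x)\}.
\]
This is an open cone, and \ref{cone:saving} follows from \eqref{eqn:stable}. Every integral $\gamma$ with $\gamma^2\geq0$ satisfies $\nu(\gamma)\leq|\gamma^+|\leq A_\infty(\gamma)$. By continuity, $\cU$ contains only classes of negative square.

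Now let $\phi$, $\ell$ and $h$ be as in Corollary~\ref{cor:competitor}. Lemma~\ref{lemma:spheres} gives $A_\infty(\ell)\leq\phi\cdot\ell$ and $A_\infty([h])<\phi\cdot[h]$. Hence $\ell+s[h]\in\cU$ for all $s>0$, and $\ell$ lies in the closure of $\cU$. The rays of these classes $\ell$ are dense among the isotropic rays by Proposition~\ref{prop:lattice}~\ref{lat:close} and Lemma~\ref{lemma:dense}. This proves \ref{cone:closure}.
\end{proof}

\begin{rmk}
We do not know whether $\cU$ has full measure among the classes of negative square. Our argument also does not show that the surfaces of Theorem~\ref{thm:main} can be taken embedded or strictly stable.
\end{rmk}

\subsection{Lagrangian minimizers on polarized K3 surfaces}

We finally apply the construction to $E=\Lag(X,v)$. Up to scale, every polarized K3 surface with its Ricci-flat K\"ahler form is $(X_v,\omega_v)$ for a polarization $v$. By \cite{LLS21}, every class in $E$ is a sum of classes of special Lagrangians, of possibly different phases.

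\begin{thm}
\label{thm:lag}
Let $(X_v,\omega_v)$ be a polarized K3 surface.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{lag:torus}
There is a piecewise smooth Lagrangian torus whose area is less than the total area of any collection of special Lagrangians which represents its class.
\item\label{lag:cones}
There are infinitely many Lagrangian spheres, no two of which cover the same surface, each having a conical singularity and minimizing area among the Lagrangian spheres in its class.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a root $\delta\in E$ and $0<\eta<1/4$, and let $\phi$, $h$ and $f$ be given by Corollary~\ref{cor:competitor}. A special Lagrangian $L$ is holomorphic and has its class in $E$, so $\area(L)\geq\phi\cdot[L]$ by Lemma~\ref{lemma:criterion}. Since $\area(h)<\phi\cdot[h]$, this proves \ref{lag:torus}.

Apply Theorem~\ref{thm:existence}~\ref{ex:lag} to $f$. As in the proof of Theorem~\ref{thm:main}, one of the resulting spheres $S$ satisfies $\area(S)<\phi\cdot[S]$, and $[S]\in E$ because $S$ is Lagrangian. By Lemma~\ref{lemma:criterion}, $S$ is not holomorphic. So it is not special Lagrangian, and it must have a conical singularity. Moreover,
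\[
1-3K\eta<\frac{\widehat\delta^{\,+}\cdot[S]}{\area(S)}<1.
\]
Letting $\eta\to0$ gives infinitely many positive values of this ratio, which proves \ref{lag:cones}.
\end{proof}

\end{document}
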